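\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fM}{\mathfrak M}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\mloc}{m_{\mathrm{loc}}}
\newcommand{\mper}{m_{\mathrm{per}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
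\title[Sharp averaging times for analytic Hamiltonian flows]{Sharp averaging times for Hamiltonian flows with arbitrary analytic stagnation points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A passive scalar with small diffusivity $\nu$, stirred by a steady flow $u=\nabla^\perp H$ on a compact surface, first becomes constant along streamlines and then diffuses across them. We determine the duration of the first stage for every real-analytic $H$. Degenerate centres and saddles, curves of stagnation points and no-slip walls are all allowed. Unless the period is constant on an annulus of streamlines, this duration is comparable to $\nu^{-m/(m+2)}$ for an explicit rational $m\ge1$. Namely, $m$ is the largest among the orders of flatness of the period function and the numbers $k-1-1/\delta$, where $k$ is the multiplicity of $H$ at a stagnation point and $\delta$ is Hironaka's contact exponent. In particular, the period function alone does not determine the averaging time. The proof rests on a resolvent estimate for the full advection-diffusion operator.
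\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A tracer released in a steady two-dimensional eddy at large P\'eclet number $\nu^{-1}$ forgets its initial state in two steps. Neighbouring streamlines are travelled with different periods, the resulting shear creates small scales, and after an \emph{averaging time} $T_a$ diffusion has replaced the tracer by its mean on each streamline. Only on the scale $\nu^{-1}$ does this mean spread across streamlines, as described by Freidlin and Wentzell \cite{FW}. Rhines and Young \cite{RY} asked how large $T_a$ is, and predicted $T_a\simeq\nu^{-1/3}$. For shear and radial flows the answer is $\nu^{-m/(m+2)}$, where $m$ measures the flatness of the velocity profile \cite{BCZ,Wei,ABN,CZD,CZG}. These results use the fact that streamline averaging commutes with the Laplacian.

Much less is known without symmetry. Bru\`e, Coti Zelati and Marconi \cite{BCZM} showed that averaging is never faster than $\nu^{-1/3}$, and that a non-degenerate elliptic point slows it down. Vukadinovic \cite{Vuk} compared the equation with one in which the coefficients of the Laplacian are averaged. Dolce, Johansson and Sorella \cite{DJS} considered a single eddy around a non-degenerate elliptic point. They obtained the expected rate for a projected model problem, and for the true equation up to an error which is small when the flow is nearly radial. They left open the cases of unbounded period and of hyperbolic points, and asked whether the error tends to zero on subdiffusive times \cite[Section 6]{DJS}.

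Here we compute $T_a$ for all real-analytic Hamiltonians, whatever their stagnation set.

\subsection{Main results}
Let $M$ be a compact connected oriented Riemannian surface with smooth, possibly empty, boundary. Bounded planar domains and the flat torus are the main examples. Let $H\in C^\infty(M)$ be constant on each component of $\partial M$ and let $u=\nabla^\perp H$. For $\nu\in(0,1]$ we consider
\begin{equation}\label{eq:ad}
\partial_t\rho+\cL\rho=0,\qquad \cL:=u\cdot\nabla-\nu\Delta,\qquad \rho|_{t=0}=\rho^{in},
\end{equation}
with homogeneous Dirichlet or Neumann conditions. Let $P_0$ be the orthogonal projection of $L^2(M)$ onto the kernel of $u\cdot\nabla$, and $P_\perp=I-P_0$. On a closed streamline, $P_0f$ is the time average of $f$. Norms without a subscript are $L^2$ norms or operator norms on $L^2$. We define
\[
T_a(\nu):=\inf\big\{t\ge0:\ \|P_\perp\e^{-t'\cL}\|\le\tfrac12\ \text{ for all }t'\ge t\big\}.
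\]

We call $H$ \emph{locally analytic} if every point has a smooth chart, with values in a half-plane at boundary points, in which $H$ is the restriction of a non-constant real-analytic function. This covers non-constant analytic functions on analytic surfaces with analytic boundary. By finite determinacy \cite[Vol.~I]{AGV}, it also covers smooth functions whose critical points are interior and have finite Milnor number.

\begin{definition}\label{def:m}
Let $H$ be locally analytic.
\begin{enumerate}
\item For $z\in M$, let $k=k(z)\ge1$ be the order of vanishing of $H-H(z)$ at $z$. The \emph{contact exponent} $\delta(z)\in[1,\infty]$ is the supremum of the numbers $d$ for which there are smooth coordinates centred at $z$ in which every monomial $x^ay^b$ of the Taylor series of $H-H(z)$ satisfies $a/d+b\ge k$. We set
\[
\mloc(z):=k(z)-1-1/\delta(z).
\]
\item Let $\cO$ be the union of the closed streamlines and of the non-degenerate elliptic points. The period $T$ extends to a smooth function on $\cO$. For $z\in\cO$, let $\mper(z)\in\{1,2,\dots,\infty\}$ be the order of vanishing of $T-T(z)$ at $z$.
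\end{enumerate}
Finally,
\[
m:=\max\Big\{\sup_M\mloc,\ \sup_{\cO}\mper\Big\}\in[1,\infty],\qquad \lambda_\nu:=\nu^{\frac m{m+2}}.
\]
\end{definition}

The number $\delta$ is the maximal contact exponent from the resolution of plane curve singularities \cite{BK}. It is the order of contact of the complex branches of $\{H=H(z)\}$, see \eqref{eq:contact}.

\begin{theorem}\label{th:main}
Let $H$ be locally analytic with $m<\infty$. There is $C>0$ such that, for all $\nu\in(0,1]$ and $t\ge0$,
\begin{align}
\|P_\perp\e^{-t\cL}\|+\|\e^{-t\cL}P_\perp\|&\le C(1+\lambda_\nu t)^{-1/2},\label{eq:upper}\\
\|P_\perp\e^{-t\cL}P_\perp\|&\ge1-C\lambda_\nu t.\label{eq:lower}
\end{align}
In particular $T_a(\nu)\simeq\nu^{-m/(m+2)}$.
\end{theorem}

For analytic flows this gives a complete classification.

\begin{corollary}\label{cor:analytic}
Let $M$, its metric and its boundary be real-analytic, and let $H$ be real-analytic and non-constant. If the period is constant on an open annulus of closed streamlines, then $T_a(\nu)\simeq\nu^{-1}$. Otherwise $m$ is finite and rational, and $T_a(\nu)\simeq\nu^{-m/(m+2)}$.
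\end{corollary}

\begin{remark}[On the local exponent]
On the box $|x|\le\ell^{1/\delta}$, $|y|\le\ell$ the Hamiltonian varies by $\ell^k$. The flow crosses the box in a time given by area over flux, which is $\ell^{-\mloc}$, while diffusion crosses it in time $\ell^2/\nu$. Balancing the two gives the time $\nu^{-\mloc/(\mloc+2)}$. The content of \eqref{eq:upper} is that no finer feature of the singularity is slower. This mechanism cannot be read from the period function: the Hamiltonians $y^4+x^{12}$ and $y^6+x^6$ have proportional period functions, but their averaging times are $\nu^{-4/7}$ and $\nu^{-2/3}$. These and other examples, including cellular flows and no-slip walls, are in Section~\ref{sec:examples}.
\end{remark}

The homogenization statement that is conditional in \cite[Proposition 1.7]{DJS} also follows. Let $V$ be the space of first integrals of $u$ in $H^1_0(M)$ or $H^1(M)$, according to the boundary condition. Let $A_0$ be the self-adjoint operator on the range of $P_0$ defined by the form $\int|\nabla f|^2$ on $V$.

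\begin{corollary}\label{cor:hom}
Under the assumptions of Theorem~\ref{th:main}, let $\rho^{in}\in L^2(M)$ and let $t_\nu$ satisfy $\lambda_\nu t_\nu\to\infty$. Then
\[
\lim_{\nu\to0}\ \sup_{t\ge t_\nu}\|\rho(t)-\e^{-\nu tA_0}P_0\rho^{in}\|=0.
\]
\end{corollary}

\subsection{Stationary estimates}
We work with $\cL$ itself rather than with a projected or averaged operator, so the commutator $[P_0,\Delta]$ never appears. The bound \eqref{eq:upper} is a consequence of the following theorem.

\begin{theorem}\label{th:res}
Under the assumptions of Theorem~\ref{th:main}, there is $C>0$ such that, for all $\nu\in(0,1]$, $\lambda\in\R\setminus\{0\}$ and $f\in D(\cL)$,
\begin{align}
\|(\cL-i\lambda)^{-1}\|&\le C\big(\lambda_\nu^{-1}+|\lambda|^{-1}\big),\label{eq:res}\\
\lambda_\nu\|P_\perp f\|^2&\le C\big(\nu\|\nabla f\|^2+\lambda_\nu^{-1}\|\cL f\|^2\big).\label{eq:static}
\end{align}
\end{theorem}

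The first estimate splits every solution into a part decaying like $\e^{-c\lambda_\nu t}$ and a part varying slowly in time. The second shows that the slow part is nearly constant on streamlines.

\subsection{Main difficulties and discussion}
Near a singular level set, one streamline passes through regions of very different shapes. It lingers where the flow is slow, and it feels diffusion mostly in narrow, fast passages elsewhere. Action-angle variables degenerate, and $P_0$ is in general unbounded on $H^1$. We deal with this in three steps.

First, we cover the complement of the singular level sets by curved cells in which the flow is uniformly regular. The cells are built on the Puiseux roots of $H$, in the spirit of Phong and Stein \cite{PS}. Along a streamline, the local P\'eclet number takes each dyadic value only on a bounded number of cells. This is why no logarithm is lost.

Second, we treat bands of streamlines on which advection dominates. To detect the shear at all frequencies $\lambda$ at once, we multiply the solution by the conjugate of a slightly shifted copy, and follow the phase of this product once around the band. This is a van der Corput type version of the commutator method used for shear flows in \cite{GNRS}. It needs the derivative of the period, and diffusion in a single cell.

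Third, we show that a solution at frequency zero is nearly constant in the remaining layer. Such layers are classical for non-degenerate separatrices \cite{FP,NPR}. Here they can have many scales, and we use a Hardy-type iteration which moves outwards along the branches of the singularity. Its local input is a Poincar\'e inequality with the transport derivative measured in $H^{-1}$, as in \cite{AAMN}. A diamagnetic inequality reduces all other frequencies in the layer to frequency zero.

Let us compare with the closest works. The results of \cite{DJS} need only $H\in C^3$, and we do not study their model operator. For locally analytic $H$, Theorem~\ref{th:main} removes their near-radial assumption and answers the three questions above for the equation \eqref{eq:ad} itself. Lower bounds due to the period function, on regular annuli and at non-degenerate elliptic points, go back to \cite{BCZM}. That paper also states a rate $\nu^{6/7+}$ for the flow $\sin x\sin y$, deduced from inviscid mixing; see \cite[Remark 3.3]{DJS} on this deduction. For this flow our formula gives $\nu^{1/2}$. Inviscid mixing for a class of flows with isolated degenerate critical points is studied in \cite{HLZ}, for data supported away from stagnation points and separatrices.

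\subsection*{Plan of the paper}
Section~\ref{sec:toolbox} contains the geometry. In Section~\ref{sec:time} we prove Theorem~\ref{th:main} and its corollaries, assuming Theorem~\ref{th:res}, which is proved in Section~\ref{sec:pseudo}. Examples are given in Section~\ref{sec:examples} and open questions in Section~\ref{sec:conclusion}. Constants in $\lesssim$ and $\simeq$ depend only on $M$ and $H$ unless stated otherwise.

\section{Toolbox: the geometry of the streamlines}\label{sec:toolbox}

Near any point, an analytic function has no critical value other than its value at that point. Hence $H$ has finitely many critical values. Let $\mathcal V$ be a finite set containing them and the boundary values of $H$, and put
\[
\Gamma:=H^{-1}(\mathcal V),\qquad h:=\operatorname{dist}(H,\mathcal V).
\]
The set $\Gamma$ has zero area, and $M\setminus\Gamma$ is a finite union of annuli foliated by closed streamlines. Each annulus has two \emph{ends}, on which $h$ is small and labels the streamlines.

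\subsection{The period function}
At a non-degenerate elliptic point, the Morse lemma gives coordinates with $h=x^2+y^2$. If $J$ is the area density, then $T=\frac12\int_0^{2\pi}J(\sqrt h\cos\phi,\sqrt h\sin\phi)\dd\phi$. This is a smooth function of $h\ge0$, and it is analytic in the analytic setting. We measure the shear by
\[
\omega:=\frac hT\Big|\frac{\mathrm dT}{\mathrm dH}\Big|.
\]

\begin{lemma}\label{lem:period}
On each end, $T\simeq h^{\beta-1}|\log h|^j$ as $h\to0$, with $\beta\in(0,1]$ and $j\in\{0,1\}$. Moreover, one of the following holds.
\begin{enumerate}
\item[(i)] $\beta<1$ and $\omega\simeq1$.
\item[(ii)] $\beta=j=1$ and $\omega\simeq|\log h|^{-1}$.
\item[(iii)] $T\simeq1$, and the end converges to a closed streamline or to a non-degenerate elliptic point. If $\mper$ is finite there, then $\omega\simeq\varrho^{\,\mper}$, where $\varrho$ is the distance to the limit.
\end{enumerate}
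\end{lemma}

\begin{proof}
We recall the classical argument of \cite{Jea}, see also \cite[Vol.~II, Chapter 7]{AGV}. By Hironaka's theorem, in the form stated in \cite{Ati}, a neighbourhood of $z_0\in\Gamma$ is the image of a surface under a proper map which is a diffeomorphism off $\Gamma$. In suitable local coordinates $\xi$ upstairs, $H-H(z_0)$ is plus or minus a monomial, and the Jacobian is a monomial times a unit. The end corresponds to a union of open quadrants. Hence, for a cutoff $\chi$ near $0$, the Mellin transform $\int h^z\chi(h)T(h)\dd h$ is a finite sum of integrals
\[
\int_{\xi_1,\xi_2>0}\xi_1^{Az+a}\xi_2^{Bz+b}\phi(\xi)\dd\xi,\qquad \phi\in C_c^\infty(\R^2),
\]
with non-negative integers $a,b,A,B$ and $A+B\ge1$. Integration by parts continues it meromorphically, with poles of order at most two at negative rationals and rapid decay on vertical lines. So $T$ has an asymptotic expansion in the functions $h^{\alpha-1}|\log h|^j$, $\alpha>0$, $j\in\{0,1\}$, which can be differentiated term by term. Since $u$ is Lipschitz, $T$ is bounded below. This gives the asymptotics of $T$, and (i) or (ii) when $T$ is unbounded.

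Let $T$ be bounded. If the limit set of the end has no stagnation point, it is a closed streamline. If it contains a stagnation point $z_0$, Gr\"onwall's inequality shows that the streamlines shrink to $z_0$, so the end is a punctured neighbourhood of $z_0$. Were the Hessian degenerate, we would have $h\lesssim y^2+|x|^3$ in suitable coordinates. Then $\int_0^hT\gtrsim h^{5/6}$, a contradiction. The formula for $\omega$ follows by Taylor expansion.
\end{proof}

If $\mper$ is finite at every point, the lemma shows that $\mathrm dT/\mathrm dH$ vanishes on finitely many streamlines only. From now on we assume $m<\infty$ and add the corresponding values to $\mathcal V$. Thus $\omega>0$ on $M\setminus\Gamma$.

\subsection{Cells adapted to the singular level sets}
Let $z_0\in\Gamma$ have multiplicity $k$ and contact exponent $\delta$. Take a chart centred at $z_0$ in which $H$ is analytic, with $M=\{y\ge0\}$ if $z_0\in\partial M$. After a linear change preserving this half-plane, the theorems of Weierstrass and Puiseux give
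\begin{equation}\label{eq:puiseux}
H-H(z_0)=U(x,y)\prod_{j=1}^k\big(y-\zeta_j(x)\big),\qquad U(0)\neq0,\quad|\zeta_j(x)|\le|x|/2.
\end{equation}
Here $U$ is analytic and, for each sign of $x$, the $\zeta_j$ are convergent complex Puiseux series in $|x|$. With the convention $|x|^\infty=0$,
\begin{equation}\label{eq:contact}
\max_{i,j}|\zeta_i(x)-\zeta_j(x)|\simeq|x|^\delta.
\end{equation}
Indeed, subtracting from $y$ the mean of the roots, which is analytic, shows that $\delta$ is at least the order of the left-hand side. Conversely, let $d>1$ be admissible in Definition~\ref{def:m} for coordinates $(x',y')$. Then $\{y'=0\}$ is a graph $y=\phi(x)$, and \eqref{eq:puiseux} is $O(|x|^{dk})$ for $|y-\phi(x)|\le|x|^d$. This interval contains a point at distance $\gtrsim|x|^d$ from all roots. Evaluating there gives $|\zeta_j-\phi|\lesssim|x|^d$ for every $j$.

At the other points of $\Gamma$ near $z_0$, the function \eqref{eq:puiseux} is a unit times $(y-\zeta_j)^b$ with $b\le k$, and $b=k$ only if $\delta=\infty$. There $\mloc=b-1\le\mloc(z_0)$.

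We cover $\Gamma$ by finitely many squares $\{|x|,|y|<x_0\}$, each small enough that \eqref{eq:puiseux} and the leading-order asymptotics of the Puiseux series used below hold on a much larger square. Let $Z$ be the set of their centres. By the above, $\sup\mloc$ is attained on $Z$ and is rational. On $M\setminus\Gamma$ we define a length $r$ and a width $w$ by
\[
r:=\operatorname{dist}(\cdot,Z),\qquad \frac1w:=\sum_{j=1}^{k_*}\Big(\frac{|\nabla^jH|}h\Big)^{1/j},\qquad k_*:=\max_Mk.
\]
Removing from each square small discs around the other centres, we get \emph{patches} which still cover $\Gamma$ and on which $r\simeq|(x,y)|$.

\begin{lemma}\label{lem:cells}
Every $z\in M\setminus\Gamma$ is the centre of a \emph{cell} $C(z)\subset M\setminus\Gamma$, with a chart $\Phi_z:[-1,1]^2\to C(z)$, $\Phi_z(0)=z$, such that the following properties hold uniformly in $z$.
\begin{enumerate}
\item[(a)] On $C(z)$, the functions $h,r,w$ are comparable to their values at $z$, and $|\partial_{p_2}\Phi_z|\lesssim w\lesssim r$. In the coordinates $p=\Phi_z^{-1}$, the following are bounded in every $C^n$: the function $G=(H-H(z))/h(z)$; the area density divided by $r(z)w(z)$, and its reciprocal; the field $w(z)e$, for any fixed smooth vector field $e$; the transition maps to overlapping cells.
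\item[(b)] $|\nabla G(0)|\gtrsim1$ and $\sum_{j=1}^{k_*}|\partial_{p_2}^jG(0)|\gtrsim1$.
\item[(c)] $rw/h\lesssim w^{-m}$.
\item[(d)] For all $a,\theta>0$, the integral of $1/(rw)$ over $\{a\le h\le2a,\ \theta\le w/r\le2\theta\}$ is $\lesssim1$.
\item[(e)] Let $K\ge2$. To every $z$ close enough to $\Gamma$, depending on $K$, one can assign measurably a point $z^+$ in the same end, with
\[
\tfrac12Kh(z)\le h(z^+)\le K^Ch(z),\qquad r(z^+)\gtrsim r(z),\qquad \tfrac wr(z^+)\gtrsim\tfrac wr(z).
\]
The image of the area measure under $z\mapsto z^+$ is at most $C/K$ times the area measure. These constants do not depend on $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Away from $\Gamma$ we use small squares with second side along $\nabla H$. Near $\Gamma$ we work in a patch containing $z=(x,y)$, and set $w_0=\min_j|y-\zeta_j(x)|$. Let $c>0$ be small.

If $|y|\ge|x|$, then $w_0\simeq r$ and $h\simeq r^k$. We take $\Phi_z(p)=z+c|z|p$.

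If $|y|<|x|$, say with $x>0$, let $\zeta_i$ be a nearest root and put
\[
\gamma=\Re\zeta_i,\qquad Y=y-\gamma(x),\qquad d_j=\zeta_j-\gamma .
\]
Each $d_j$ is either zero, in which case we set $q_j=\infty$, or a Puiseux series of order $q_j\ge1$. Thus $|d_j|\simeq x^{q_j}$ and $|(x\partial_x)^nd_j|\lesssim|d_j|$. Since $w_0^2=Y^2+|d_i|^2$ and $|Y-d_j|\ge w_0$, we have $|Y-d_j|\simeq w_0+|d_j|$. Hence
\begin{equation}\label{eq:Pi}
h\simeq\Pi(x,w_0),\qquad\Pi(x,b):=\prod_{j=1}^k\big(b+|d_j(x)|\big).
\end{equation}
We take $\Phi_z(p)=(x',\gamma(x')+Y+cw_0p_2)$ with $x'=x(1+cp_1)$.

\smallskip\noindent\textbf{Proof of (a) and of the second part of (b).}
On the cell, each factor of \eqref{eq:puiseux}, divided by its value at $z$, is $1+O(c)$ in every $C^n$. Since $\gamma'$ and its $x\partial_x$ derivatives are bounded, this gives the bounds on $G$, on the density and on $w_0e$. Along the $p_2$ axis, \eqref{eq:puiseux} divided by its value at $z$ is, up to a factor $1+O(w_0)$ in $C^k$, a polynomial of degree $k$. It has bounded coefficients, value $1$ at $0$, and a root of modulus $\simeq1/c$. This gives the second part of (b). These upper and lower bounds on derivatives show that $w\simeq w_0$.

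For two overlapping cells there are three possibilities. Both may be comparable to discs. They may be built in the same chart on curves $\gamma$ whose difference is $O(w)$, together with its $x\partial_x$ derivatives. Or they may be built, at distance $\simeq1$ from $Z$, on the same smooth arc of $\Gamma$. In each case the transition map is bounded.

\smallskip\noindent\textbf{Proof of (c) and (d).}
By \eqref{eq:contact}, for $0<b\le1$,
\begin{equation}\label{eq:type}
\Pi(x,b)\gtrsim b^{k-1}(b+x^\delta)\ge x\,b^{k-1/\delta}\ge x\,b^{m+1}.
\end{equation}
This proves (c) when $|y|<|x|$. For a fixed nearest root, the conditions in (d) give $\prod_j(\theta x+x^{q_j})\simeq a$. This determines $x$ up to a bounded factor, and $|Y|\lesssim\theta x$, so (d) follows. When $|y|\ge|x|$, both claims follow from $h\simeq r^k$ and $k-2\le m$.

\smallskip\noindent\textbf{Proof of (e) and of the first part of (b).}
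Consider the finitely many dilations
\[
z\mapsto sz,\qquad(x,Y)\mapsto(x,sY),\qquad(x,Y)\mapsto(sx,s^qY),
\]
where $q$ is one of the finite $q_j$. Take any sequence of points with $h\to0$, so that $w\to0$. We claim that, along a subsequence, one of the dilations multiplies $h$ by $s^\kappa+o(1)$ and $w_0$ by $s^q+o(1)$, uniformly for $s\in[1,K]$. Here $1\le\kappa\le C$, and $q=1$ for the first two dilations.

If $w/r\not\to0$, then $r\to0$ and the first dilation works with $\kappa=k$. Otherwise we may assume that the nearest root is fixed and that each ratio $|d_j|/w_0$ converges in $[0,\infty]$. If every limit is $0$ or $\infty$, the second dilation works. In this case $\kappa$ is the number of zero limits, which is positive because $|d_i|\le w_0$. If some limit is finite and non-zero, then $x\to0$ and $w_0\simeq x^q$, where $q$ is the corresponding $q_j$. The third dilation then multiplies each $Y-d_j$ by $s^{\min(q,q_j)}+o(1)$. This proves the claim.

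Along the subsequence, the path traced by the dilation has bounded speed in the cell, and $G$ is bounded in $C^2$. Since $\kappa\ge1$, $|\nabla G(0)|$ cannot tend to zero, which proves (b). The claim also shows that, for $z$ near $\Gamma$, some dilation with $s=K$ satisfies the inequalities in (e) and is reached by a path avoiding $\Gamma$. We use the first such dilation in the list. Each dilation is injective, with Jacobian at least $K$ in the chart.
\end{proof}

\subsection{Coordinates on bands of streamlines}
The flow crosses a cell in time $rw/h$, and diffusion crosses it in time $w^2/\nu$. The ratio of these times is
\[
\sigma^2:=\frac{\nu r}{hw}.
\]
Fix a streamline in $M\setminus\Gamma$, on which $H=H_0$. Let $h,T,\omega$ be the values on it, and let $\sigma_*$ be the maximum of $\sigma$ on it. Its \emph{band} $\cB$ is the part of its annulus where $\eta:=(H-H_0)/(c_1h)$ lies in $(-2,2)$.

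\begin{lemma}\label{lem:bands}
There are $c_1,c_2>0$ such that every band has coordinates $(s,\eta)\in(\R/N\Z)\times(-2,2)$, with $N\ge4$ depending on the band, and the following properties. Here $\sigma$ is evaluated on the central streamline and regarded as a function of $s$.
\begin{enumerate}
\item[(a)] For $z$ on the central streamline, $\{|s-s(z)|\le1\}\subset C(z)$, and the set $\{|s-s(z)|\le\frac12,\ |\eta|\le1\}$ contains $C'(z):=\Phi_z([-c_2,c_2]^2)$.
\item[(b)] There are a function $\tau\simeq rw/h$ and real vector fields $X=(X_i)$ such that
\[
u\cdot\nabla=\tau^{-1}\partial_s,\qquad\mathrm dA=c_1h\,\tau\dd s\dd\eta,\qquad\nu\tau\,\nabla f\cdot\nabla\psi=Xf\cdot X\psi.
\]
They satisfy $|\partial^\alpha\tau|\lesssim\tau$ and $|\partial^\alpha X_i|\lesssim\sigma$ for $|\alpha|\le2$.
\item[(c)] $\sigma_*|\partial_\eta f|\lesssim|Xf|$ for $-1\le s\le2$.
\item[(d)] For all $t>0$,
\begin{equation}\label{eq:sums}
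\int_{\{\sigma\le t\}}\sigma^2\dd s\lesssim t^2,\qquad\lambda_\nu\int_{\{\sigma\le t\}}\tau\dd s\lesssim t^{\frac{2m}{m+2}}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cells}(a),(b), near the centre of any cell one of the functions $\pm p_1,\pm p_2$ increases along the flow at a rate $\simeq h/(rw)$. In the cell of a point where $\sigma=\sigma_*$, the streamline has a point near the centre with $|\partial_{p_2}G|\gtrsim1$. Otherwise compactness would give a limit function $G$ whose zero set near $0$ is a vertical segment, against Lemma~\ref{lem:cells}(b). Near this point the increasing function can be taken to be $\pm p_1$.

Cover the streamline by a cyclic chain of arcs, each of length comparable to a small fixed constant in its cell. We arrange that consecutive arcs overlap in a fixed proportion, that the middle third of each arc meets no other arc, and that one arc is centred at the point just found. Let $t_i$ be the increasing coordinate on the $i$-th arc. For small $c_1$, the band is the union of flow boxes over these arcs, with coordinates $(t_i,\eta)$. Put $\mathrm ds=\sum_i\chi_i(t_i)\dd t_i$, where the $\chi_i\ge0$ are uniformly smooth bump functions, equal to a large constant except near the ends of the arcs. This form is closed. The resulting coordinates $(s,\eta)$ and the cell coordinates are locally bounded smooth functions of each other, which gives (a).

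Write $|\nabla f|^2=\sum_i|e_if|^2$ with finitely many smooth fields $e_i$, and set $X_i=\sqrt{\nu\tau}\,e_i$. Then (b) follows from Lemma~\ref{lem:cells}(a). Place $\{-1\le s\le2\}$ in the middle third of the special arc. There $s$ depends only on $p_1$, so $\partial_\eta$ is a bounded multiple of $\partial_{p_2}$ and has length $\lesssim w$. This is (c).

We have $\mathrm dA/(rw)\simeq\mathrm ds\dd\eta$, and $\sigma$ determines $w/r$ on the streamline. By Lemma~\ref{lem:cells}(d), each set $\{s:t\le\sigma\le2t\}$ therefore has measure $\lesssim1$. By Lemma~\ref{lem:cells}(c), $\tau^{1+2/m}\lesssim\tau/w^2\simeq\sigma^2/\nu$, that is, $\lambda_\nu\tau\lesssim\sigma^{2m/(m+2)}$. Summing over dyadic values of $\sigma$ gives (d).
\end{proof}

On each patch, $r/w$ is comparable to a subanalytic function. Its maximum over a streamline in a given end is then comparable to a subanalytic function of $h$, and hence to a power of $h$ \cite{BM}. Since $r/w\gtrsim1$, Lemma~\ref{lem:period} gives on each end
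\begin{equation}\label{eq:rate}
\sigma_*^2/T\simeq\nu h^{-\beta'}|\log h|^{-j}\qquad\text{for some }\beta'>0.
\end{equation}

\section{From the stationary estimates to the averaging time}\label{sec:time}

In this section we assume Theorem~\ref{th:res}.

\subsection{Proof of Theorem \ref{th:main}}
\textbf{The upper bound.} We follow the proof of the Gearhart--Pr\"uss theorem (see \cite{HS}), keeping the spectrum near the origin apart. The operator $\mathsf L=\cL/\lambda_\nu$ is maximally accretive. Let $R(z)=(\mathsf L-z)^{-1}$. By \eqref{eq:res}, a Neumann series and accretivity, there is $c>0$ such that
\[
\|R(z)\|\lesssim1+|z|^{-1}\qquad\text{if }z\ne0\text{ and }\Re z\le c\min\{1,|\Im z|\}.
\]
For $f\in D(\cL)$ and $t>0$, we shift the contour in the Laplace inversion formula and obtain
\[
\e^{-t\mathsf L}f=S(t)f+\frac1{2\pi i}\int_{\Re z=c,\ |\Im z|\ge1}\e^{-tz}R(z)f\dd z,\qquad S(t):=\frac1{2\pi i}\int_\Lambda\e^{-tz}R(z)\dd z.
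\]
The path $\Lambda$ joins $c-i$ to $c+i$ along the rays from the origin through these points, and passes to the left of the origin on the circle $|z|=(1+t)^{-1}$. The operator $\mathsf LR(z)=I+zR(z)$ is bounded on $\Lambda$, so
\[
\|S(t)\|\lesssim1,\qquad\|\mathsf LS(t)\|\lesssim(1+t)^{-1}.
\]
By Plancherel's theorem, $\int_\R\|R(-1+i\lambda)f\|^2\dd\lambda\le\pi\|f\|^2$. By the resolvent identity, $\int\|R(z)f\|^2|\mathrm dz|\lesssim\|f\|^2$ on the two half-lines, and the same holds for $R(z)^*$. We integrate by parts once, using $R'=R^2$, and apply the Cauchy--Schwarz inequality. This gives $\|\e^{-t\mathsf L}-S(t)\|\lesssim\e^{-ct}$ for $t\ge1$, and the bound is trivial for $t\le1$.

Since $\nu\|\nabla f\|^2=\Re\langle\cL f,f\rangle$, inequality \eqref{eq:static} yields
\[
\|P_\perp S(t)f\|^2\lesssim\|\mathsf LS(t)f\|\,\|S(t)f\|+\|\mathsf LS(t)f\|^2\lesssim(1+t)^{-1}\|f\|^2.
\]
This bounds the first term of \eqref{eq:upper}. The second follows by duality, because $\cL^*$ is the operator associated with $-H$.

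\smallskip\noindent\textbf{The lower bound.} It suffices to find $\lambda\in\R$ and a non-zero $f\in C_c^\infty(M\setminus\partial M)$ with
\begin{equation}\label{eq:quasimode}
P_0f=0,\qquad\|(\cL-i\lambda)f\|\lesssim\lambda_\nu\|f\|.
\end{equation}
Indeed, Duhamel's formula then gives $\|\e^{-t\cL}f-\e^{-i\lambda t}f\|\lesssim\lambda_\nu t\|f\|$. We may assume that $\ell:=\nu^{1/(m+2)}$ is small. Note that $\ell^m=\nu\ell^{-2}=\lambda_\nu$.

Suppose that $m=\mper(z_0)$. Let $\varrho=|H-H(z_0)|$ on one side of the streamline through $z_0$, or $\varrho=|H-H(z_0)|^{1/2}$ if $z_0$ is an elliptic point. On $\{\ell<\varrho<2\ell\}$ there is an angle $\theta\in\R/\Z$ with $u\cdot\nabla\theta=1/T$ and $|\nabla^n\theta|\lesssim\ell^{-n}$; at an elliptic point this is seen by rescaling. Take $f=\chi(\varrho/\ell)\e^{2\pi i\theta}$ with $\chi\in C_c^\infty(1,2)$, and $\lambda=2\pi/T(z_0)$. As $|T-T(z_0)|\lesssim\ell^m$ on the support, \eqref{eq:quasimode} holds.

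Otherwise $m=\mloc(z_0)$ for some $z_0\in Z$. Let $\bar\zeta$ be the mean of the roots in \eqref{eq:puiseux}. Put $x=\ell^{1/\delta}$ if $\delta<\infty$, and let $x$ be a small constant if $\delta=\infty$. For a large constant $A$, the point $z=(x,\bar\zeta(x)+A\ell)$ lies above all real roots, hence in $M$. By \eqref{eq:contact}, it has $w\simeq\ell$, $r\simeq x$ and $h\simeq\ell^k$, so that $h/(rw)\simeq\ell^m$. Take $f=u\cdot\nabla\psi$, where $\psi$ equals $p\cdot\nabla^\perp G(0)$ times a fixed cutoff in the cell $C(z)$. Then $P_0f=0$. By Lemma~\ref{lem:cells}(a),(b), the function $\ell^{-m}f$ is bounded in $C^2$ in the cell coordinates and has size $\simeq1$ at the centre. Hence $\|\cL f\|\lesssim(\ell^m+\nu\ell^{-2})\|f\|$, which is \eqref{eq:quasimode} with $\lambda=0$.\qed

\subsection{Proof of Corollary \ref{cor:analytic}}
The Poincar\'e inequality always gives $T_a\lesssim\nu^{-1}$. If $T$ is constant on an annulus, a fixed function $f=\chi(H)\e^{2\pi i\theta}$ supported in it satisfies $\|(\cL-2\pi i/T)f\|\lesssim\nu\|f\|$. So $T_a\gtrsim\nu^{-1}$. Otherwise $\mper$ is finite everywhere, because $T$ is analytic on $\cO$. By Lemma~\ref{lem:period}, it equals $1$ outside finitely many streamlines and points. We have seen that $\sup\mloc$ is finite and rational, so Theorem~\ref{th:main} applies.\qed

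\subsection{Proof of Corollary \ref{cor:hom}}
By \eqref{eq:upper}, the contribution of $P_\perp\rho^{in}$ tends to zero. For $f\in L^2$, the functions $f_\nu=(1+\cL/\nu)^{-1}f$ are bounded in $H^1$, and $u\cdot\nabla f_\nu\to0$ in distributions. Every weak limit lies in $V$, and testing against $V$ identifies it as $(1+A_0)^{-1}P_0f$. By compactness, the convergence is strong in $L^2$. The Trotter--Kato theorem \cite[Chapter 1, Theorem 6.1]{EK} then gives $(\e^{-t\cL}-\e^{-\nu tA_0})P_0\rho^{in}\to0$, uniformly for bounded $\nu t$. Both terms converge to the same constant at the rate $\e^{-c\nu t}$, so the convergence is uniform for $t\ge0$.\qed

\section{Pseudospectral bounds for the full operator}\label{sec:pseudo}

We now prove Theorem~\ref{th:res}. Let $f\in D(\cL)$ and $g=(\cL-i\lambda)f$. For \eqref{eq:static} we take $\lambda=0$ and $\mu=\lambda_\nu$. For \eqref{eq:res} we take $\mu=\min\{\lambda_\nu,|\lambda|\}$. If $\mu\le C_*\nu$ for a given constant $C_*$, both estimates follow from the Poincar\'e inequality, after splitting off the constants in the Neumann case. So we assume throughout that
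\[
C_*\nu\le\mu\le\lambda_\nu
\]
with $C_*$ large. In particular $\nu$ is small. We write
\[
\cE(Q):=\int_Q\big(\nu|\nabla f|^2+\mu^{-1}|g|^2\big)\dd A,\qquad\cE:=\cE(M).
\]
On each end, let $h_\mu$ be the small value of $h$ at which the right-hand side of \eqref{eq:rate} equals $\mu$. It is as small as we wish when $C_*$ is large. We call a band \emph{outer} if its central streamline does not lie in the part $\{h<h_\mu\}$ of an end.

\subsection{Bounds on bands}
On a band, integrals and norms are taken with respect to $\mathrm ds\dd\eta$, or $\mathrm d\eta$ for functions of $\eta$ alone. For compactly supported $\psi\in H^1$, the equation reads
\begin{equation}\label{eq:weak}
\int(\partial_sf-i\lambda\tau f)\bar\psi+\int Xf\cdot X\bar\psi=\int\tau g\bar\psi .
\end{equation}
We put
\[
E:=\int\big(|Xf|^2+\mu^{-1}\tau|g|^2\big)=\frac{\cE(\cB)}{c_1h},\qquad\vartheta:=\mu T,\qquad n:=|\lambda|T.
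\]
Note that $\tau\lesssim\int\tau\dd s\simeq T$, and that $\sigma$ and $\tau$ change by bounded factors on unit arcs. We first check that outer bands have enough shear.

\begin{lemma}\label{lem:shear}
On every outer band, $\sigma_*^2\lesssim\vartheta\lesssim1$ and $\vartheta^3\lesssim\omega^2\sigma_*^2$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:rate}. By \eqref{eq:sums} with $t=\sigma_*$, we have $\vartheta^{1+2/m}\lesssim\sigma_*^2$. Hence $\vartheta\lesssim1$, and $\vartheta^3\lesssim\sigma_*^2$ because $m\ge1$. This settles all bands with $\omega\simeq1$.

In case (ii) of Lemma~\ref{lem:period}, we have $\sigma_*^2\gtrsim\nu/h$ and $\vartheta^3\lesssim\nu|\log h|^3$, which suffices. In case (iii), $w\simeq\varrho$, so $\omega\gtrsim w^m$ and $\sigma_*^2\simeq\int\sigma^2\dd s\simeq\nu/w^2$. The first bound gives $w^2\gtrsim\nu/\mu$. Therefore $\omega^2\sigma_*^2\gtrsim\nu(\nu/\mu)^{m-1}\ge\mu^3\simeq\vartheta^3$.
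\end{proof}

The next lemma says that mass is carried along any part of a band where advection dominates. It holds on all bands.

\begin{lemma}\label{lem:transport}
Fix a real $\chi\in C_c^\infty(-2,2)$. For $F\in H^1(-2,2)$, let $v=f-F(\eta)$ and $\fm(s)=\int\chi^2|v|^2\dd\eta$. Let $I$ be an arc, or the whole circle, on which $\sigma\lesssim1$. Then, for all unit arcs $J,J'\subset I$,
\[
\int_J\fm\lesssim\int_{J'}\fm+E+\sigma_*^2\|F'\|^2+n^2\|\chi F\|^2 .
\]
\end{lemma}

\begin{proof}
Let $\fM$ be the supremum of $\int_J\fm$ over unit arcs in $I$. Take $\varphi(s)$ supported in $I$, with $\varphi'=\mathbf 1_J-\mathbf 1_{J'}$ and $|\varphi|\le1$. The real part of \eqref{eq:weak} with $\psi=\varphi\chi^2v$ is
\[
\frac12\int_J\fm-\frac12\int_{J'}\fm=\Re\int Xf\cdot X(\varphi\chi^2\bar v)-\Re\int\tau(g+i\lambda F)\varphi\chi^2\bar v .
\]
We have $|X(\varphi\chi^2)|\lesssim\sigma|\chi|\mathbf 1_I$. By \eqref{eq:sums}, $\int_I(\sigma^2+\mu\tau)\dd s\lesssim1$ and $\|XF\|\lesssim\sigma_*\|F'\|$. So the right-hand side is
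\[
\lesssim E+\sigma_*^2\|F'\|^2+\big(E^{1/2}+n\|\chi F\|\big)\fM^{1/2}.
\]
Taking the supremum over $J$ and using Young's inequality, we conclude.
\end{proof}

From now on $\chi$ equals $1$ on $[-1,1]$ and is supported in $[-\frac32,\frac32]$.

\begin{proposition}\label{prop:band}
On every outer band the following holds.
\begin{enumerate}
\item[(a)] If $\lambda=0$, there is $F=F(\eta)$ with $\int\tau\chi^2|f-F|^2\lesssim TE$ and $\sigma_*^2\|F'\|^2\lesssim E$.
\item[(b)] If $|\lambda|\ge\mu$, then $\int\tau\chi^2|f|^2\le\varepsilon\int\tau|f|^2+C_\varepsilon\mu^{-1}E$ for every $\varepsilon>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We distinguish two cases, according to a small constant $c_0$ fixed in the first one.

\smallskip\noindent\textbf{Case $n\le c_0$.}
Let $F=\int_0^1f\dd s$ and $v=f-F$. By Lemma~\ref{lem:bands}(c), $\sigma_*^2\|F'\|^2\lesssim E$. Let $\psi=\chi^2\int_0^sv\dd s'$ for $0\le s\le1$, and $\psi=0$ elsewhere. With $\fm_0=\int_0^1\fm$, we have
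\[
\int\partial_sf\,\bar\psi=-\fm_0,\qquad\|X\psi\|^2\lesssim\fm_0+E.
\]
So \eqref{eq:weak} gives $\fm_0\lesssim E+(E^{1/2}+n\|\chi F\|)\fm_0^{1/2}+n\fm_0$. If $c_0$ is small, this and Lemma~\ref{lem:transport} yield
\begin{equation}\label{eq:lowv}
\frac1T\int\tau\chi^2|v|^2\lesssim\sup_J\int_J\fm\lesssim E+n^2\|\chi F\|^2 .
\end{equation}
This proves (a). For (b), we test \eqref{eq:weak} with $\chi^2F$, which removes the term $\partial_sf$. Using $\sigma_*^2\lesssim\vartheta$ and \eqref{eq:lowv}, we find
\[
n\|\chi F\|^2\lesssim n\big(E+n^2\|\chi F\|^2\big)+E+(\vartheta E)^{1/2}\|\chi F\|.
\]
Since $\vartheta\le n\le c_0$, it follows that $\|\chi F\|^2\lesssim E/\vartheta$. Together with \eqref{eq:lowv}, this gives $\int\tau\chi^2|f|^2\lesssim TE/\vartheta=E/\mu$.

\smallskip\noindent\textbf{Case $n>c_0$.}
Let $a>0$ be small; implicit constants will not depend on $a$. We shall shift $f$ by the amount $\ell:=a\vartheta/(n\omega)$. By Lemma~\ref{lem:shear}, $\vartheta/\omega\lesssim\sigma_*\vartheta^{-1/2}\lesssim1$, so
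\begin{equation}\label{eq:ell}
\ell(1+n)\lesssim a,\qquad\ell/\sigma_*\lesssim\vartheta^{-1/2}.
\end{equation}
Let $\fM$ be the supremum of $\int_J\int_{|\eta|\le7/4}|f|^2$ over unit arcs $J$. Lemma~\ref{lem:transport}, with $F=0$ and a wider cutoff, gives
\begin{equation}\label{eq:M}
T\fM\lesssim\int\tau|f|^2+TE.
\end{equation}
Fix a real $\alpha\in C_c^\infty(-1,2)$, positive on $[0,1]$, with $\int\alpha^2=1$. Put $f_1=\chi(\eta)f$, $f_2=\alpha(s)f_1$ and $\mathcal R=\partial_sf_1-i\lambda\tau f_1$. With the norm $\|\psi\|_*^2=\int|X\psi|^2+(\sigma^2+\mu\tau)|\psi|^2$, equation \eqref{eq:weak} and Lemma~\ref{lem:shear} give
\begin{equation}\label{eq:R}
|\langle\mathcal R,\psi\rangle|\lesssim E^{1/2}\|\psi\|_*,\qquad\|f_1\|_*^2\lesssim E+\vartheta\fM.
\end{equation}

\emph{Step 1: the shift barely changes $f_2$.}
By Lemma~\ref{lem:bands}(c), $\|\partial_\eta f_2\|\lesssim E^{1/2}/\sigma_*+\fM^{1/2}$. By \eqref{eq:weak}, $\partial_sf_2=F_0+\operatorname{div}F_1$ with
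\[
\|F_0\|\lesssim(1+n)\fM^{1/2}+E^{1/2},\qquad\|F_1\|\lesssim E^{1/2}.
\]
For $\xi\in\R^2$ with $|\xi|\le3\ell$, Plancherel's theorem and \eqref{eq:ell} give
\begin{equation}\label{eq:shift}
\|f_2(\cdot+\xi)-f_2\|\lesssim\ell\big(\|\partial_\eta f_2\|+\|F_0\|\big)+\|F_1\|\lesssim a\fM^{1/2}+(E/\vartheta)^{1/2}.
\end{equation}

\emph{Step 2: the phase gained in one turn.}
Write $p=(s,\eta)$, and let $T(\eta)=\int\tau\dd s$ be the period. For $\xi\in(\ell,2\ell)^2$ set
\[
\Theta_\xi(\eta)=\lambda\big(T(\eta+\xi_2)-T(\eta)\big),\qquad
\phi_\xi(p)=\int_0^s\big[\lambda\big(\tau(\cdot+\xi)-\tau\big)-\alpha^2\Theta_\xi\big](s',\eta)\dd s'.
\]
The function $\Theta_\xi$ has a fixed sign, and $|\Theta_\xi|\simeq\ell n\omega=a\vartheta$. The phase $\phi_\xi$ is periodic in $s$. By Lemma~\ref{lem:bands}(b),
\begin{equation}\label{eq:phase}
|\phi_\xi|+|\nabla_p\phi_\xi|+\ell|\nabla_\xi\phi_\xi|\lesssim\ell n\lesssim a.
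\end{equation}
Let $\Upsilon(\xi)=\ell^{-2}\Upsilon_1(\xi/\ell)$, where $\Upsilon_1\in C_c^\infty((1,2)^2)$ is a probability density. Define
\[
\mathsf A\psi(p)=\int\mathsf K(p,\xi)\psi(p+\xi)\dd\xi,\qquad\mathsf K(p,\xi)=\Upsilon(\xi)\e^{-i\phi_\xi(p)}.
\]
The integral of $\partial_s\big(\mathsf K(p,\xi)f_1(p+\xi)\overline{f_1(p)}\big)$ in $p$ and $\xi$ vanishes. Expanding the derivative, we obtain
\begin{equation}\label{eq:identity}
-i\iint\alpha^2\Theta_\xi\,\mathsf K(p,\xi)f_1(p+\xi)\overline{f_1(p)}\dd p\dd\xi=\langle\mathcal R,\mathsf A^*f_1\rangle+\langle\mathsf Af_1,\mathcal R\rangle.
\end{equation}

\emph{Step 3: the two sides of \eqref{eq:identity}.}
By \eqref{eq:phase}, $|\mathsf K|+|\nabla_p\mathsf K|+\ell|\nabla_\xi\mathsf K|\lesssim\ell^{-2}\mathbf 1_{|\xi|\le3\ell}$. The kernel $\overline{\mathsf K(p+\xi,-\xi)}$ of $\mathsf A^*$ obeys the same bounds. As in Friedrichs' lemma,
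\[
[X_i,\mathsf A]f_1(p)=\int(X_i\mathsf K)f_1(p+\xi)\dd\xi+\int\mathsf K\,\big(X_i(p)-X_i(p+\xi)\big)\cdot\nabla_\xi f_1(p+\xi)\dd\xi.
\]
After an integration by parts in $\xi$, this is bounded by $C\sigma\ell^{-2}\int_{|\xi|\le3\ell}|f_1(p+\xi)|\dd\xi$. Hence $\|\mathsf Af_1\|_*+\|\mathsf A^*f_1\|_*\lesssim\|f_1\|_*$. By \eqref{eq:R}, the right-hand side of \eqref{eq:identity} is $\lesssim E+(\vartheta E\fM)^{1/2}$.

On the left-hand side we replace $\e^{-i\phi_\xi}\alpha f_1(\cdot+\xi)$ by $f_2$. By \eqref{eq:ell}, \eqref{eq:shift} and \eqref{eq:phase}, the difference has norm $\lesssim a\fM^{1/2}+(E/\vartheta)^{1/2}$. Since $\Theta_\xi$ has a fixed sign,
\[
a\vartheta\|f_2\|^2\lesssim a\vartheta\,\fM^{1/2}\big(a\fM^{1/2}+(E/\vartheta)^{1/2}\big)+E+(\vartheta E\fM)^{1/2}.
\]
Thus $\|f_2\|^2\lesssim a\fM+a^{-3}E/\vartheta$. By Lemma~\ref{lem:transport} with $F=0$, and by \eqref{eq:M},
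\[
\int\tau\chi^2|f|^2\lesssim T\big(\|f_2\|^2+E\big)\lesssim a\int\tau|f|^2+a^{-3}\mu^{-1}E.
\]
Choosing $a$ small in terms of $\varepsilon$ proves (b).
\end{proof}

\subsection{Bounds close to the singular level sets}
In this subsection $\lambda=0$. We first compare $f$ near $z$ with $f$ near the point $z^+$ of Lemma~\ref{lem:cells}(e). Set
\[
D(z):=\frac1{r(z)w(z)}\inf_{c\in\mathbb C}\int_{C(z)\cup C(z^+)}|f-c|^2\dd A.
\]

\begin{lemma}\label{lem:boxes}
Fix $K$. For points close to $\Gamma$ and small $\nu$, with constants depending on $K$:
\begin{enumerate}
\item[(a)] $h(z)D(z)\lesssim\sigma(z)^{-2}\cE$ if $\sigma(z)\le1$;
\item[(b)] $\sum_lh(z_l)D(z_l)\lesssim\cE$ if $\sigma(z_l)=1$ and the $h(z_l)$ lie in distinct dyadic intervals;
\item[(c)] $\int_{\{\sigma\ge1\}}|f(z)-f(z^+)|^2\dd A\lesssim\lambda_\nu^{-1}\cE$.
\end{enumerate}
\end{lemma}

\begin{proof}
We shall find a width $b$ and sets $Q^*\supset Q\supset C(z)\cup C(z^+)$ such that
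\begin{equation}\label{eq:box}
\inf_c\int_Q|f-c|^2\dd A\lesssim\frac{b^2}\nu\,\cE(Q^*).
\end{equation}
These sets are allowed to cross $\Gamma$.

Let $|y|<x$, and use the notation of the proof of Lemma~\ref{lem:cells}. Let $b_\nu$ solve $b_\nu\Pi(x,b_\nu)=\nu x$, and put $b=\max\{w_0,b_\nu\}$. By \eqref{eq:Pi}, $b\simeq w$ if $\sigma(z)\le1$, and $b\simeq b_\nu$ if $\sigma(z)\ge1$. The time $t_Q=xb/\Pi(x,b)$ is at most $b^2/\nu$, and it is $\lesssim b^{-m}$ by \eqref{eq:type}. Hence $t_Q\lesssim\lambda_\nu^{-1}$. If $\sigma(z)\ge1$, then $b^2/\nu\simeq t_Q\lesssim\lambda_\nu^{-1}$.

\smallskip\noindent\textbf{Curved rectangles.}
Suppose that $b\le c_Kx$, with $c_K$ small. Use the coordinates $(\xi_1,\xi_2)$ given by $x'=x\xi_1$, $y'=\gamma(x')+b\xi_2$. For $A=A(K)$ large, let $Q$ be the part of $M$ where
\[
\xi_1\in I:=[1/A,\min\{A,2x_0/x\}],\qquad|\xi_2|\le A.
\]
For $\xi_1\in I$, each non-zero $|d_j|/b$ ranges over an interval of bounded logarithmic length. By the pigeonhole principle there is $B\ge A$, bounded in terms of $A$, such that each $j$ satisfies on all of $I$
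\[
\text{either}\quad|d_j|\le Bb/(10k)\quad\text{or}\quad|d_j|\ge10kBb .
\]
The index $i$ is of the first kind. On the strip $S=I\times[B,2B]$ we therefore have
\[
Y\partial_Y\log h=\sum_j\frac Y{Y-d_j}+O(Bb)\ge\frac12.
\]
So $\hat H=(H-H(z_0))/\Pi(x,b)$ is bounded in $C^2(S)$, and $|\partial_2\hat H|\gtrsim1$ on $S$.

If $z_0\in\partial M$, the boundary is a curve $Y=d_j$ with $d_j(x)\le b$. Thus $d_j$ is of the first kind or negative, and $S$ lies above the boundary. In all cases, let $Q^*$ be the part of $M$ in $I\times[-A,2B]$. Its vertical sections are intervals containing $[B,2B]$.

We rescale the equation $u\cdot\nabla f=g+\nu\Delta f$ and test it against $H^1_0(S)$. With norms on the left in the variables $\xi$, and norms on the right over $Q^*\subset M$,
\[
(xb)^{\frac12}\Big(\|\partial_2f\|_{L^2(Q^*)}+\|\partial_2\hat H\,\partial_1f-\partial_1\hat H\,\partial_2f\|_{H^{-1}(S)}\Big)\lesssim b\|\nabla f\|+t_Q\Big(\|g\|+\frac\nu b\|\nabla f\|\Big).
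\]
By the bounds on $t_Q$, the square of the right-hand side is $\lesssim b^2\nu^{-1}\cE(Q^*)$. Dividing by $\partial_2\hat H$, we control $\nabla_\xi f$ in $H^{-1}(S)$. Ne\v cas' inequality \cite{Nec},
\[
\inf_c\|f-c\|_{L^2(S)}\lesssim\|\nabla_\xi f\|_{H^{-1}(S)},
\]
and the Poincar\'e inequality on vertical segments now give \eqref{eq:box}.

\smallskip\noindent\textbf{Discs.}
Suppose that $b>c_Kx$ or $|y|\ge|x|$. If $\sigma(z)\le1$, then $w\simeq r$ and we redefine $b=r$. If $\sigma(z)\ge1$, then $r^k\lesssim\nu$ and we redefine $b=\nu^{1/k}$. In the latter case $b^2/\nu\le\lambda_\nu^{-1}$, since $k-2\le m$. The two choices are comparable when $\sigma(z)=1$. Let $Q=Q^*$ be the disc, or half-disc, around $z_0$ whose radius is a large multiple of $b$. Then \eqref{eq:box} is the usual Poincar\'e inequality.

\smallskip\noindent\textbf{Conclusion.}
If $\sigma(z)\le1$, then $b\simeq w$ and \eqref{eq:box} gives $hD\lesssim\sigma^{-2}\cE(Q^*)$. This proves (a). For points with $\sigma\ge1$, it is enough to use one disc for each centre, and one rectangle for each root and each dyadic range of $x$. The corresponding sets $Q^*$ have bounded overlap. At points with $\sigma=1$, the value $h=\nu r/w$ is determined by $Q$ up to a bounded factor. This proves (b). For (c), we compare both $f(z)$ and $f(z^+)$ with the constant in \eqref{eq:box}, use the area bound of Lemma~\ref{lem:cells}(e), and sum over $Q$.
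\end{proof}

\begin{proposition}\label{prop:layer}
Let $\lambda=0$ and let $\Omega=\{h\le2h_\mu\}$ be the layer in a given end. There is a constant $c_\Omega$ such that
\[
\int_\Omega|f-c_\Omega|^2\dd A\lesssim\mu^{-1}\cE.
\]
\end{proposition}

\begin{proof}
Let $K$ be large, to be fixed before $C_*$. Constants depending on $K$ are denoted by $C_K$. Let $\Omega'=\{h_\mu\le h\le8K^Ch_\mu\}$, with $C$ as in Lemma~\ref{lem:cells}(e).

\emph{Step 1: the outer edge.}
Bands centred in $\Omega'$ are outer, and $T\lesssim T/\sigma_*^2\le C_K/\mu$ on them by \eqref{eq:rate}. By Proposition~\ref{prop:band}(a), on the part $\{|\eta|\le1\}$ of such a band, $f$ differs from a constant by at most $C_K\mu^{-1}\cE$ in squared $L^2(\mathrm dA)$ norm. We cover $\Omega'$ by at most $C_K$ of these sets, consecutive ones sharing a fixed proportion of their area. This gives a constant $c_\Omega$ such that $v=f-c_\Omega$ satisfies
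\begin{equation}\label{eq:top}
\int_{\Omega'}|v|^2\dd A\le C_K\mu^{-1}\cE.
\end{equation}

\emph{Step 2: the part where $\sigma\le1$.}
Let $h_l=2^{1-l}h_\mu$ and $\Omega_l=\{h_l/2<h\le h_l\}$, so that $\Omega=\bigcup_{l\ge0}\Omega_l$. Define
\[
\mathsf a(z)=\frac1{r(z)w(z)}\int_{C'(z)}|v|^2\dd A,\qquad\mathsf a_l=\sup_{\Omega_l\cap\{\sigma\le1\}}\mathsf a,\qquad W_l=h_l\min\{T(h_l),\mu^{-1}\}.
\]
We set $\mathsf a_l=0$ if the set is empty. This happens for all large $l$, because $\sigma^2\gtrsim\nu/h$. By \eqref{eq:sums}, the region where $h\simeq h_l$ and $\sigma\lesssim1$ has area $\lesssim W_l$. Covering $\Omega_l\cap\{\sigma\le1\}$ by sets $C'(z)$ with bounded overlap, we get
\begin{equation}\label{eq:thick}
\int_{\Omega_l\cap\{\sigma\le1\}}|v|^2\dd A\lesssim W_l\mathsf a_l.
\end{equation}
If $l<0$ and $h_l\le4K^Ch_\mu$, Lemma~\ref{lem:transport} on the whole circle and \eqref{eq:top} give $W_l\mathsf a_l\le C_K\mu^{-1}\cE$.

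Let $l\ge0$ with $\mathsf a_l>0$, and choose $z\in\Omega_l\cap\{\sigma\le1\}$ with $\mathsf a(z)\ge\mathsf a_l/2$. Let $\cB_l$ be the band of its streamline. Follow this streamline from $z$ to the first point $z_l$ where $\sigma=\min\{1,\sigma_*\}$. We apply Lemma~\ref{lem:transport} with $F=c_\Omega$ on this arc, extended by one unit at both ends. Together with Lemma~\ref{lem:bands}(a), it gives
\[
\mathsf a_l\lesssim\frac1{r(z_l)w(z_l)}\int_{C(z_l)}|v|^2\dd A+\frac{\cE(\cB_l)}{h_l}\lesssim\mathsf a(z_l^+)+C_KD(z_l)+\frac{\cE(\cB_l)}{h_l}.
\]
By Lemma~\ref{lem:cells}(e), $\sigma(z_l^+)\le1$ for large $K$, and $z_l^+\in\Omega_{l'}$ with $K/4\le2^{l-l'}\le2K^C$. By Lemma~\ref{lem:period}, $W_l\lesssim2^{-\beta(l-l')/2}W_{l'}$. We multiply by $W_l$ and sum:
\begin{equation}\label{eq:recursion}
\sum_{l\ge0}W_l\mathsf a_l\le CK^{-\beta/2}\sum_{l\ge0}W_l\mathsf a_l+C_K\mu^{-1}\cE+C_K\sum_{l\ge0}W_lD(z_l).
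\end{equation}
In the last sum, the terms with $\sigma(z_l)=1$ add up to at most $C_K\mu^{-1}\cE$, by Lemma~\ref{lem:boxes}(b). For the others $\sigma(z_l)=\sigma_*$, and Lemma~\ref{lem:boxes}(a) and \eqref{eq:rate} give
\[
W_lD(z_l)\le C_K\frac T{\sigma_*^2}\cE\le C_K2^{-\beta'l/2}\mu^{-1}\cE.
\]
For large $K$, the first term on the right of \eqref{eq:recursion} is absorbed. By \eqref{eq:thick}, the integral of $|v|^2$ over $\Omega\cap\{\sigma\le1\}$ is at most $C_K\mu^{-1}\cE$.

\emph{Step 3: the part where $\sigma\ge1$.}
By Lemma~\ref{lem:boxes}(c) and the area bound in Lemma~\ref{lem:cells}(e),
\[
\int_{\Omega\cap\{\sigma\ge1\}}|v|^2\dd A\le2\int_\Omega|v(z^+)|^2\dd A+C_K\mu^{-1}\cE\le\frac CK\int_{\Omega\cup\Omega'}|v|^2\dd A+C_K\mu^{-1}\cE.
\]
We add Step 2, use \eqref{eq:top}, and absorb the integral over $\Omega$ by taking $K$ large.
\end{proof}

\subsection{Proof of Theorem \ref{th:res}}
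Let $M'$ be the complement in $M\setminus\Gamma$ of the sets $\{h<h_\mu\}$. We cover $M'$ by the parts $\{|\eta|\le1\}$ of outer bands with bounded overlap.

\smallskip\noindent\textbf{Proof of \eqref{eq:static}.}
On any union of streamlines, $P_0f$ is the best approximation of $f$ by functions constant on streamlines. We sum Proposition~\ref{prop:band}(a) over the bands, using $T\lesssim\mu^{-1}$, and Proposition~\ref{prop:layer} over the finitely many ends. This gives $\|P_\perp f\|^2\lesssim\mu^{-1}\cE$, which is \eqref{eq:static}.

\smallskip\noindent\textbf{Proof of \eqref{eq:res}.}
Now $|\lambda|\ge\mu$. As $\nu\|\nabla f\|^2=\Re\langle g,f\rangle$, we have $\cE\le\mathcal F:=\|f\|\|g\|+\mu^{-1}\|g\|^2$. Proposition~\ref{prop:band}(b) gives, for every $\varepsilon>0$,
\begin{equation}\label{eq:outer}
\int_{M'}|f|^2\dd A\le\varepsilon\|f\|^2+C_\varepsilon\mu^{-1}\mathcal F.
\end{equation}
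To treat the layers, we compare $|f|$ with a solution at frequency zero. We have $f=(\mu+\cL-i\lambda)^{-1}(g+\mu f)$, and $\e^{-t\cL}$ preserves positivity. Hence
\[
|f|\le\tilde f:=(\mu+\cL)^{-1}\big(|g|+\mu|f|\big).
\]
The function $d=\tilde f-|f|$ satisfies $0\le d\le\tilde f$ and $\cL\tilde f=|g|-\mu d$. Testing with $\tilde f$, we find
\[
\nu\|\nabla\tilde f\|^2+\mu\|d\|^2\le\|g\|\big(\|f\|+\|d\|\big).
\]
Therefore $\nu\|\nabla\tilde f\|^2+\mu\|d\|^2+\mu^{-1}\|\cL\tilde f\|^2\lesssim\mathcal F$. Proposition~\ref{prop:layer}, applied to $\tilde f$, gives in each layer a constant $c_\Omega$ with $\int_\Omega\big||f|-c_\Omega\big|^2\dd A\lesssim\mu^{-1}\mathcal F$. By Lemma~\ref{lem:period}, the areas of $\Omega$ and $\Omega\cap M'$ are comparable. Thus
\[
\int_\Omega|f|^2\dd A\lesssim\int_{M'}|f|^2\dd A+\mu^{-1}\mathcal F.
\]
Combining this with \eqref{eq:outer} for small $\varepsilon$, we get $\|f\|^2\lesssim\mu^{-1}\mathcal F$, that is, $\|f\|\lesssim\mu^{-1}\|g\|$. Since $\cL$ has compact resolvent, \eqref{eq:res} follows.\qed

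\section{Examples}\label{sec:examples}

\subsection{Degenerate elliptic points}
Let $H=y^{2a}+x^{2b}$ on $M=\{H\le1\}$, with integers $1\le a\le b$ and $b\ge2$. By scaling, $T$ is a multiple of $H^{\frac1{2a}+\frac1{2b}-1}$, so $\mper\equiv1$. At the origin, $k=2a$ and $\delta=b/a$. Hence
\[
m=\max\{1,\ 2a-1-a/b\},
\]
and we obtain, for instance,
\[
\begin{array}{c|cccc}
H&y^2+x^4&y^4+x^6&y^4+x^{12}&y^6+x^6\\ \hline
m&1&7/3&8/3&4\\
T_a&\nu^{-1/3}&\nu^{-7/13}&\nu^{-4/7}&\nu^{-2/3}
\end{array}
\]
In the last two cases, $T$ is a multiple of $H^{-2/3}$. The first eddy attains the Rhines--Young time. This is impossible with a non-degenerate centre, where $\mper\ge2$.

\subsection{Cellular flows}
Let $H=(\sin x\sin y)^n$ on the torus. The streamlines $|\sin x\sin y|=q$ have period
\[
T=\frac4{nq^{n-1}}\int_0^{\pi/2}\big(1-(1-q^2)\sin^2\phi\big)^{-1/2}\dd\phi,
\]
whose derivative is negative for $0<q\le1$. So $\mper=1$ on closed streamlines and $\mper=2$ at the centres. Moreover $\mloc=n-1$ on the sides of the cells and $\mloc=2n-2$ at their corners. Thus $T_a\simeq\nu^{-1/2}$ for $n=1$, and $T_a\simeq\nu^{-(n-1)/n}$ for $n\ge2$.

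\subsection{No-slip walls}
Let $u$ vanish on the wall $\{y=0\}$. Where the wall shear is not zero, $k=2$ and $\delta=\infty$, so $\mloc=1$. At an ordinary separation point, modelled by $H=y^2(x+cy)$, we have $k=3$ and $\delta=1$, so again $\mloc=1$. Neither causes any delay beyond $\nu^{-1/3}$. At the birth of a separation bubble, modelled by $H=y^2(y+x^2)$, we have $k=3$ and $\delta=2$. Then $\mloc=3/2$, and $T_a\simeq\nu^{-3/7}$ unless another point has a larger exponent.

\section{Concluding remarks}\label{sec:conclusion}

\subsection*{On the decay in time}
The time-scale in \eqref{eq:upper} is sharp, but we do not claim that the power $1/2$ is. The best power may depend on the singularities of $H$.

\subsection*{On bifurcations}
Our constants depend on $H$, and $m$ can jump in an analytic family. An estimate that is uniform in such families would describe the crossover between exponents, for instance between $1/3$ and $3/7$ at the onset of separation.

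\subsection*{On flat Hamiltonians}
Local analyticity was used only through the geometric statements of Section~\ref{sec:toolbox} and the rectangles of Lemma~\ref{lem:boxes}. For smooth Hamiltonians with flat points or infinitely many eddies, one does not expect a power law, and a geometric formula for $T_a$ remains to be found.

\end{document}
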